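\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}

\title[The sharp remainder in Berezin-Li-Yau inequalities]
{The sharp remainder in Berezin-Li-Yau inequalities with magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the remainder in the Berezin-Li-Yau inequality, up to dimensional constants, for every open set of finite measure and every constant magnetic field. In the plane this gives an explicit correction of the optimal order $N^{3/2}$ to the sum of the first $N$ eigenvalues. We deduce that the non-magnetic Berezin inequality holds on all such sets for some Riesz exponents below one, and that sets of given volume which minimise the eigenvalue sum converge to a ball as $N\to\infty$.
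\end{abstract}

\maketitle

\section{\bf Introduction}

Throughout, $\Omega\subset\R^d$, $d\ge2$, is a non-empty open set of finite measure and $A$ is a smooth real vector potential on $\R^d$. Closing the form $\|(i\nabla+A)u\|^2$ on $C_0^\infty(\Omega)$ defines the magnetic Dirichlet Laplacian $H_\Omega(A)$, with eigenvalues $\lambda_1(\Omega;A)\le\lambda_2(\Omega;A)\le\dots$. We are interested in their sums $S_N(\Omega;A)=\sum_{j\le N}\lambda_j(\Omega;A)$ and in the deficit of their Riesz means,
$$
\D_\gamma(\Omega,A,\Lambda)=L^{cl}_{\gamma,d}\,|\Omega|\,\Lambda^{\gamma+\frac d2}-\tr(H_\Omega(A)-\Lambda)_-^\gamma,\qquad
L^{cl}_{\gamma,d}=\frac{\Gamma(\gamma+1)}{(4\pi)^{\frac d2}\Gamma(\gamma+1+\frac d2)} .
$$
For $A=0$, Berezin \cite{Be} proved that $\D_\gamma\ge0$ if $\gamma\ge1$. The dual statement, due to Li and Yau \cite{LY}, is
\begin{equation}\label{ly}
S_N\ \ge\ C_d\,|\Omega|^{-\frac2d}N^{1+\frac2d},\qquad C_d=\tfrac d{d+2}\,(L^{cl}_{0,d})^{-\frac2d}.
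\end{equation}
Erd\H os, Loss and Vougalter \cite{ELV} extended both bounds to constant magnetic fields. For such fields the condition $\gamma\ge1$ cannot be relaxed \cite{FLW}. For general fields $\D_\gamma\geq0$ is known if $\gamma\ge\frac32$ \cite{LW}.

On smooth domains the two sides of \eqref{ly} differ by a term of order $N^{1+1/d}$. Melas \cite{Me} obtained a correction of order $N$ for $A=0$. Kova\v r\'\i k and Weidl \cite{KW} reached the same order for constant fields on bounded planar domains which satisfy a Hardy inequality:
\begin{equation}\label{kw}
S_N(\Omega;A)\ \ge\ \frac{2\pi N^2}{|\Omega|}+\frac{\sigma^2(\Omega)}{16\,c_h(\Omega)\,|\Omega|^2}\,N .
\end{equation}
The quantities $\sigma$ and $c_h$ are recalled below. The other results closest to ours are the following.
\begin{itemize}
\item For $\gamma\ge\frac32$, corrections of the right order were found in \cite{W,GLW}. For $\gamma=1$ and $A=0$, the right order was almost reached in \cite{KVW} for planar domains with some boundary regularity.
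\item For convex sets and $A=0$, Frank and Larson \cite{FL1} obtained the right order, even for some $\gamma<1$.
\item For arbitrary sets of finite measure, Frank, Larson and Pfeiffer \cite{FLP} improved the Berezin bound by a factor exponentially close to one. For a constant field $B$ in the plane their factor is $1-c\exp(-c'(\sqrt{\Lambda|\Omega|}+B|\Omega|))$.
\item For bounded sets and $A=0$, Wang and Xie \cite{WX} found a correction of order $N$ which depends on the volume only.
\end{itemize}

The aim of this paper is to find the true size of $\D_1$ without any assumption on $\Omega$ (Theorem \ref{thm:mag}). For instance, we show that in the plane, for every constant field and every $N$,
\begin{equation}\label{headline}
S_N(\Omega;A)\ \ge\ \frac{2\pi N^2}{|\Omega|}\Big(1+\frac1{1+10\sqrt N}\Big).
\end{equation}
Knowing the remainder from both sides has two further consequences. Without a field, the Berezin inequality extends below $\gamma=1$ on all sets of finite measure (Theorem \ref{thm:dir}). Moreover, the best universal coefficient of $N^{1+1/d}$ has a limit, and optimal sets converge to a ball (Theorem \ref{thm:ball}). We do not determine the value of this limit.

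\section{\bf Main results}

\subsection{Preliminaries}
The letters $c,C$ stand for positive constants which depend only on $d$ and $\gamma$, and $I_d$ is the perimeter of a ball of unit volume. The geometry of $\Omega$ enters through
\begin{equation}\label{K}
K_\Omega(\Lambda)=\min_{v\in H^1_0(\Omega)}\int_\Omega\big(|1-v|^2+\Lambda^{-1}|\nabla v|^2\big)\,dx .
\end{equation}
This is a capacitary version of the volume of a boundary layer of width $\Lambda^{-1/2}$. To compare with \cite{KW}, put
$$
\delta(x)=\dist(x,\partial\Omega),\quad R_i=\sup_\Omega\delta,\quad \Omega_\beta=\{x\in\Omega:\delta(x)<\beta\},\quad \sigma(\Omega)=\inf_{0<\beta<R_i}\frac{|\Omega_\beta|}{\beta},
$$
and let $c_h=c_h(\Omega)\le\infty$ be the best constant in $\int_\Omega|u|^2\delta^{-2}\le c_h\int_\Omega|\nabla u|^2$, $u\in H_0^1(\Omega)$.

\begin{lemma}\label{lem:K}
The function $K_\Omega(\Lambda)$ is non-increasing and $\Lambda K_\Omega(\Lambda)$ is non-decreasing. The minimiser $v$ satisfies $0\le v\le1$ and $K_\Omega(\Lambda)=\int_\Omega(1-v)$. Moreover,
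\begin{gather}
K_\Omega(\Lambda)\ \ge\ \frac{|\Omega|}{1+I_d^{-1}\sqrt\Lambda\,|\Omega|^{1/d}},\label{Kvol}\\
\int_\Omega\frac{dx}{1+c_h\Lambda\delta^2(x)}\ \le\ K_\Omega(\Lambda)\ \le\ 2\,|\Omega_{1/\sqrt\Lambda}| .\label{Khardy}
\end{gather}
\end{lemma}

For a constant field, that is for linear $A$, let $H=(i\nabla+A)^2$ in $L^2(\R^d)$. The density of states $\nu$ is defined by $f(H)(x,x)=\int f\,d\nu$, and we put $p_A(\Lambda)=\int(\Lambda-t)_+\,d\nu(t)$. Thus $p_0(\Lambda)=L^{cl}_{1,d}\Lambda^{1+d/2}$. For $d=2$ and field strength $B>0$,
\begin{equation}\label{landau}
p_A(\Lambda)=\frac B{2\pi}\sum_{k\ge1}\big(\Lambda-B(2k-1)\big)_+=\frac{\Lambda^2-\dist(\Lambda,2B\mathbb Z)^2}{8\pi}.
\end{equation}
In general $\nu$ is a convolution of planar Landau densities of states with a free one. Applying \eqref{landau} to each planar factor gives $p_A\le p_0$ in every dimension, cf.\ \cite{ELV}.

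\subsection{Main results: Dirichlet Laplacian}

\begin{theorem}\label{thm:dir}
There is $\gamma_d<1$, depending only on $d$, such that for all $\gamma\ge\gamma_d$, all $\Omega$ and all $\Lambda>0$,
$$
c\,\Lambda^{\gamma+\frac d2}K_\Omega(\Lambda)\ \le\ \D_\gamma(\Omega,0,\Lambda)\ \le\ C\,\Lambda^{\gamma+\frac d2}K_\Omega(\Lambda).
$$
In particular, the Berezin inequality holds for $\gamma\ge\gamma_d$.
\end{theorem}

\begin{remark}
The inequality $\D_0(\Omega,0,\Lambda)\ge0$ is P\'olya's conjecture. Tang and Wang \cite{TW} recently proved it for simply connected planar domains. For general sets we are not aware of an earlier result with the classical constant and $\gamma<1$. The idea of lowering $\gamma$ by means of an improved bound at $\gamma=1$ comes from the convex case in \cite{FL1}. Our $\gamma_d$ is close to one.
\end{remark}

\subsection{Main results: magnetic Dirichlet Laplacian}

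\begin{theorem}\label{thm:mag}
Let the field be constant, and put
$$
\mathcal E=\Lambda^{1+\frac d2}K_\Omega(\Lambda)+|\Omega|\,\big(p_0(\Lambda)-p_A(\Lambda)\big).
$$
Then $c\,\mathcal E\le\D_1(\Omega,A,\Lambda)\le C\,\mathcal E$ for all $\Omega$ and $\Lambda>0$. Moreover, for all $N$,
\begin{equation}\label{lyd}
S_N(\Omega;A)\ \ge\ |\Omega|^{-\frac2d}\big(C_d\,N^{1+\frac2d}+c\,N^{1+\frac1d}\big).
\end{equation}
The constants do not depend on the field.
\end{theorem}

In the plane we can keep the Landau main term and give explicit constants.

\begin{theorem}\label{thm:plane}
Let $d=2$ and let the field be constant. Then \eqref{headline} holds, and for all $\Lambda>0$,
\begin{align}
\tr(H_\Omega(A)-\Lambda)_-&\le p_A(\Lambda)\Big(|\Omega|-\frac{K_\Omega(\Lambda)}{160}\Big),\label{pl1}\\
\tr(H_\Omega(A)-\Lambda)_-&\le p_A(\Lambda)\,|\Omega|\Big(1-\frac1{1+5\sqrt{\Lambda|\Omega|/\pi}}\Big).\label{pl2}
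\end{align}
\end{theorem}

\begin{corollary}\label{cor:hardy}
If in addition $c_h(\Omega)<\infty$, then for all $N$,
$$
S_N(\Omega;A)\ \ge\ \frac{2\pi N^2}{|\Omega|}+\frac{\sigma(\Omega)}{200\sqrt{c_h(\Omega)}\,|\Omega|^{3/2}}\,N^{3/2}.
$$
\end{corollary}

\begin{remark}
This is stronger than \eqref{kw} once $N\ge157\,\sigma^2/(c_h|\Omega|)$. Inequality \eqref{pl2} replaces the exponential term of \cite{FLP} by a power. By Theorem \ref{thm:ball}, the exponent $1+\frac1d$ in \eqref{lyd} cannot be increased for any fixed field. By \eqref{Khardy}, $K_\Omega(\Lambda)$ is comparable to $|\Omega_{1/\sqrt\Lambda}|$ whenever $c_h<\infty$, however rough the boundary is.
\end{remark}

For non-constant fields we obtain the improved bound above a threshold which involves only the volume and the field strength.

\begin{corollary}\label{cor:var}
Let $b=\sup|\mathrm{curl}\,A|<\infty$. Then \eqref{lyd} holds, with a smaller $c$, for all $N\ge C\,(b\,|\Omega|^{2/d})^{2d}$.
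\end{corollary}

\section{\bf Proofs of the main results}

We use the diamagnetic inequality freely. Together with the heat kernel bound it shows that orthonormal eigenfunctions $u_j$ of $H_\Omega(A)$ satisfy
\begin{equation}\label{heat}
\sum_{\lambda_j<\Lambda}|u_j(x)|^2\le C\Lambda^{d/2}.
\end{equation}
Functions on $\Omega$ are extended by zero. We also note that $S_N\ge N\Lambda-\tr(H_\Omega(A)-\Lambda)_-$ for all $\Lambda$. With $\Lambda_N=(N/(L^{cl}_{0,d}|\Omega|))^{2/d}$ this reads
\begin{equation}\label{legendre}
S_N(\Omega;A)\ \ge\ C_d\,|\Omega|^{-\frac2d}N^{1+\frac2d}+\D_1(\Omega,A,\Lambda_N).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:K}]
The monotonicity is clear, and truncation gives $0\le v\le1$. Testing the equation $-\Lambda^{-1}\Delta v=1-v$ with $v$ gives $K_\Omega(\Lambda)=\int_\Omega(1-v)$. As in the Modica--Mortola argument \cite{Mo}, the function $\psi=2v-v^2\in W_0^{1,1}(\Omega)$ satisfies
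\begin{equation}\label{mm}
\int|\nabla\psi|\le\sqrt\Lambda\,K_\Omega(\Lambda),\qquad\int_\Omega(1-\psi)\le K_\Omega(\Lambda).
\end{equation}
The Sobolev and H\"older inequalities give
\begin{equation}\label{sob}
I_d\int\psi\le|\Omega|^{1/d}\int|\nabla\psi| ,
\end{equation}
and \eqref{Kvol} follows. For the lower bound in \eqref{Khardy}, insert Hardy's inequality into \eqref{K} and minimise pointwise. For the upper bound, take $v=\min(1,\sqrt\Lambda\,\delta)$.
\end{proof}

\subsection{Magnetic Dirichlet Laplacian}
Here the field is constant, possibly zero. Put $D=i\nabla+A$, $E_0=\inf\mathrm{spec}\,H$, $p_A=p_A(\Lambda)$, $p_0=p_0(\Lambda)$ and
$$
\rho(x)=\sum_{\lambda_j<\Lambda}|u_j(x)|^2,\qquad T=\int_{[0,2\Lambda)}t\,d\nu(t).
$$
We have $\langle u_j,(H-\Lambda)u_j\rangle=\lambda_j-\Lambda$ and $\sum_j\langle u_j,(H-\Lambda)_-u_j\rangle=|\Omega|\,p_A$. This gives the identity which also underlies \cite{KW,FLP}:
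\begin{gather}
|\Omega|\,p_A-\tr(H_\Omega(A)-\Lambda)_-=R_1+R_2,\label{id}\\
R_1=\sum_{\lambda_j<\Lambda}\langle u_j,(H-\Lambda)_+u_j\rangle,\qquad R_2=\sum_{\lambda_j\ge\Lambda}\langle u_j,(H-\Lambda)_-u_j\rangle.\notag
\end{gather}
In \cite{KW} the term $R_1$ is dropped, and $R_2$ is estimated for each momentum or Landau level. We estimate both terms at each point of $\Omega$. The pointwise use of the triangle inequality is borrowed from Rumin \cite{Ru}; see also \cite{FLLS}.

\begin{proposition}\label{prop:key}
We have $\sqrt\rho\in H_0^1(\Omega)$ and
$$
R_1\ge\frac12\int_\Omega\big(|\nabla\sqrt\rho|-\sqrt T\big)_+^2,\qquad
R_2\ge\int_\Omega\Big(\sqrt{p_A}-\sqrt{(\Lambda-E_0)_+\,\rho}\Big)_+^2 .
$$
\end{proposition}

\begin{proof}
Let $G=(H-\Lambda)_-^{1/2}$, and let $\Pi$ project onto the span of the $u_j$ with $\lambda_j<\Lambda$. Then $R_2$ is the squared Hilbert--Schmidt norm of $G(\one_\Omega-\Pi)$, so
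$$
R_2=\int_\Omega\Big\|G(\cdot,x)-G\sum_{\lambda_j<\Lambda}\overline{u_j(x)}\,u_j\Big\|^2_{L^2(\R^d)}dx .
$$
The first function has norm $\sqrt{p_A}$. The second has norm at most $\|G\|\sqrt{\rho(x)}$, and $\|G\|^2=(\Lambda-E_0)_+$. This proves the bound on $R_2$.

Next let $P=\one(H<2\Lambda)$ and $P^\perp=1-P$. Since $t\le2(t-\Lambda)$ for $t\ge2\Lambda$,
\begin{equation}\label{high}
\sum_{\lambda_j<\Lambda}\|DP^\perp u_j\|^2\le2R_1 .
\end{equation}
The operators $X_k=D_kP$, $k=1,\dots,d$, commute with the magnetic translations. Hence $|X_k(x,y)|$ depends only on $x-y$, and Bessel's inequality gives
$$
\sum_j|DPu_j(x)|^2\le\sum_k\int|X_k(x,y)|^2dy=\sum_k\int|X_k(y,x)|^2dy=(PHP)(x,x)=T.
$$
Each $|u_j|$ lies in $H_0^1(\Omega)$, hence so does $\sqrt\rho$. By the diamagnetic inequality and the Cauchy--Schwarz argument of \cite{HO},
$$
|\nabla\sqrt\rho|\le\Big(\sum_{\lambda_j<\Lambda}|Du_j|^2\Big)^{1/2}\le\sqrt T+\Big(\sum_{\lambda_j<\Lambda}|DP^\perp u_j|^2\Big)^{1/2}.
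$$
Together with \eqref{high} this proves the bound on $R_1$.
\end{proof}

We now normalise the density. Put
$$
s=\sqrt{\Lambda\rho/p_0},\qquad g=\Lambda^{-1/2}|\nabla s|,\qquad
\Phi_a=\int_\Omega\Big((1-s)_+^2+\frac12(g-a)_+^2\Big)dx .
$$

\begin{lemma}\label{lem:Phi}
For $a\ge3$ we have $K_\Omega(\Lambda)\le(4+17a^2)\,\Phi_a$. If $d=2$, then also $\Phi_3\ge|\Omega|/(1+5\sqrt{\Lambda|\Omega|/\pi})$.
\end{lemma}

\begin{proof}
Take $v=\min(2s,1)$ in \eqref{K}. The integrand vanishes a.e.\ on $\{s\ge\frac12\}$. On $\{s<\frac12\}$ it is at most
$$
1+4g^2\le1+\tfrac{17}4a^2+68(g-a)_+^2\le(4+17a^2)(1-s)^2+68(g-a)_+^2 .
$$
Since $4+17a^2\ge136$, the first claim follows. For $0\le y\le1$ we have
$$
\tfrac3{10}\,yg\le\tfrac9{10}\,y+\tfrac9{200}\,y^2+\tfrac12(g-3)_+^2\le y+\tfrac12(g-3)_+^2 .
$$
Take $y=(1-s)_+^2$. Then $\psi=1-(1-s)_+^3\in W_0^{1,1}(\Omega)$ satisfies $\int|\nabla\psi|\le10\sqrt\Lambda\,\Phi_3$ and $\int\psi\ge|\Omega|-\Phi_3$. The second claim follows from \eqref{sob} with $I_2=2\sqrt\pi$.
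\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mag}]
We have $T\le2\Lambda\,\nu([0,2\Lambda))\le p_A(4\Lambda)\le a^2p_0$ with $a=2^{1+d/2}$. Hence $R_1\ge\frac12p_0\int(g-a)_+^2$. For $y\ge0$ the function $p\mapsto p-(\sqrt p-y)_+^2$ is non-decreasing. Since $p_A\le p_0$, Proposition \ref{prop:key} gives
$$
R_2+|\Omega|(p_0-p_A)\ge\int_\Omega\big(\sqrt{p_0}-\sqrt{\Lambda\rho}\big)_+^2=p_0\int_\Omega(1-s)_+^2 .
$$
By \eqref{id} and Lemma \ref{lem:Phi}, $\D_1\ge p_0\Phi_a\ge c\,p_0K_\Omega(\Lambda)$. By \eqref{id} we also have $\D_1\ge|\Omega|(p_0-p_A)$. Thus $\D_1\ge c\,\mathcal E$, and \eqref{lyd} follows from \eqref{legendre} and \eqref{Kvol}.

For the upper bound let $v\in C_0^\infty(\Omega)$ with $0\le v\le1$. The trial operator $W=v\,\one(H<\Lambda)\,v$ satisfies $0\le W\le1$. The variational principle and the IMS localisation formula give
$$
\tr(H_\Omega(A)-\Lambda)_-\ge-\tr(H_\Omega(A)-\Lambda)W=p_A\int v^2-\nu([0,\Lambda))\int|\nabla v|^2 .
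$$
By approximation, the resulting inequality holds for the minimiser of \eqref{K}. Now $1-v^2\le2(1-v)$ and $\Lambda\,\nu([0,\Lambda))\le p_0(2\Lambda)$. Hence $R_1+R_2\le(2+2^{1+d/2})\,p_0K_\Omega(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
By complex conjugation we may assume that $B\ge0$, so that $E_0=B$. If $\Lambda\le B$, both sides of \eqref{pl1} and \eqref{pl2} vanish. Let $\Lambda>B$. By \eqref{landau},
$$
p_A\ge\frac{\Lambda^2-B^2}{8\pi}\ge\frac{(\Lambda-B)\Lambda}{8\pi},\qquad\text{so}\qquad(\Lambda-B)\rho\le p_As^2 .
$$
If $B=0$, then $T=4p_0$. If $B>0$ and $m$ Landau levels lie below $2\Lambda$, then $Bm<\frac32\Lambda$ and $T=(Bm)^2/2\pi\le9p_0$. Proposition \ref{prop:key} and $p_0\ge p_A$ therefore yield $R_1+R_2\ge p_A\Phi_3$. Now \eqref{pl1} and \eqref{pl2} follow from \eqref{id} and Lemma \ref{lem:Phi}. Finally, \eqref{headline} follows from \eqref{pl2}, $p_A\le p_0$ and \eqref{legendre}, since $\Lambda_N=4\pi N/|\Omega|$.
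\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hardy}]
Let $\Lambda=4\pi N/|\Omega|$ and $\beta=(c_h\Lambda)^{-1/2}$. If $\beta<R_i$, then \eqref{Khardy} gives $K_\Omega(\Lambda)\ge\frac12|\Omega_\beta|\ge\frac12\sigma\beta$. By \eqref{pl1},
$$
\D_1\ge\frac{\Lambda^2}{8\pi}\cdot\frac{\sigma\beta}{320}=\frac{\sqrt\pi}{320}\cdot\frac{\sigma N^{3/2}}{\sqrt{c_h}\,|\Omega|^{3/2}},
$$
and we apply \eqref{legendre}. If $\beta\ge R_i$, then $\lambda_1(\Omega;A)\ge\mu:=(c_hR_i^2)^{-1}\ge\Lambda$. Hence $S_N\ge\frac12N\Lambda+\frac12N\sqrt{\Lambda\mu}$, and the claim follows from $\sigma\le|\Omega|/R_i$.
\end{proof}

\subsection{Dirichlet Laplacian}

\begin{proof}[Proof of Theorem \ref{thm:dir}]
The case $\gamma=1$ is contained in Theorem \ref{thm:mag}. For $\gamma>1$ use
\begin{equation}\label{al}
\D_\gamma(\Lambda)=\gamma(\gamma-1)\int_0^\Lambda(\Lambda-t)^{\gamma-2}\D_1(t)\,dt
\end{equation}
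together with $K_\Omega(\Lambda)\le K_\Omega(t)\le(\Lambda/t)K_\Omega(\Lambda)$ for $t\le\Lambda$. It remains to treat $\gamma<1$. By scaling let $\Lambda=1$, and put $K=K_\Omega(1)$. It suffices to prove, with $C$ depending only on $d$, that
\begin{equation}\label{cont}
|\D_\gamma-\D_1|\le C(1-\gamma)K,\qquad\tfrac34\le\gamma\le1 .
\end{equation}

\emph{Step 1: distant energies.} Take the $u_j$ real, and let $\varphi(t)=(1-t)_+^\gamma-(1-t)_+$. The unitary Fourier transforms satisfy $\sum_j|\hat u_j(\xi)|^2=(2\pi)^{-d}|\Omega|$. Therefore
$$
\D_\gamma-\D_1=\sum_j\int\big(\varphi(|\xi|^2)-\varphi(\lambda_j)\big)|\hat u_j(\xi)|^2d\xi .
$$
Let $M(\varphi)$ be the part of this expression in which $\lambda_j<3$ and $|\xi|^2<3$. In the remaining part the integrand vanishes unless $\lambda_j<1$, $|\xi|^2\ge3$, or $\lambda_j\ge3$, $|\xi|^2<1$. By \eqref{id} with $\Lambda=2$, that part is bounded in modulus by
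$$
\sup_{t\ge0}|\varphi(t)|\;\D_1(\Omega,0,2)\le C(1-\gamma)K .
$$

\emph{Step 2: two identities.} Let $v$ be the minimiser of \eqref{K}, and put $h=1-v$ on $\Omega$. Then $h\geq0$, $\int_\Omega h=K$ and $-\Delta v=h$. Let $u=u_j$, which is bounded, let $\lambda=\lambda_j$, and let $f$ be smooth and bounded together with its derivatives. We claim that
\begin{align}
\int_\Omega(\nabla f\cdot\nabla u-\lambda fu)&=\int_\Omega h\,\big(2\nabla f\cdot\nabla u+u\,\Delta f-(\lambda+1)fu\big),\label{i1}\\
\int_\Omega h\,|\nabla u|^2&=\big(\lambda+\tfrac12\big)\int_\Omega h\,u^2 .\label{i2}
\end{align}
Testing the equation for $u$ with $vf$ shows that the left side of \eqref{i1} equals $\int h(\nabla f\cdot\nabla u-\lambda fu)-\int f\,\nabla v\cdot\nabla u$. Testing the equation for $v$ with $fu$ gives
$$
-\int f\,\nabla v\cdot\nabla u=-\int hfu+\int u\,\nabla v\cdot\nabla f=-\int hfu+\int h\,\mathrm{div}(u\nabla f),
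$$
where we used $\int\mathrm{div}(u\nabla f)=0$. This proves \eqref{i1}. To obtain \eqref{i2}, test the equation for $u$ with $hu$ and the equation for $v$ with $u^2$.

\emph{Step 3: resolvents.} Let $|z|=1$, $y=|1-z|>0$ and $r_z(t)=(z-t)^{-1}$. Note that $|z-t|\ge y/2$ for $t\ge0$. Define $f_j$ by
$$
\overline{f_j}=(\bar z+\Delta)^{-1}\,\one(-\Delta<3)\,u_j .
$$
Since $r_z(t)-r_z(\lambda)=(t-\lambda)r_z(t)r_z(\lambda)$, Plancherel's theorem gives
$$
M(r_z)=\sum_{\lambda_j<3}r_z(\lambda_j)\int_\Omega(\nabla f_j\cdot\nabla u_j-\lambda_jf_ju_j).
$$
By Bessel's inequality and $d\ge2$, we have at every point
$$
\sum_j\big(|f_j|^2+|\nabla f_j|^2+|\Delta f_j|^2\big)\le C\int_{|\xi|^2<3}\frac{d\xi}{|z-|\xi|^2|^2}\le\frac Cy .
$$
By \eqref{heat} and \eqref{i2}, $\sum_{\lambda_j<3}\int h\,(u_j^2+|\nabla u_j|^2)\le CK$. Hence \eqref{i1} and the Cauchy--Schwarz inequality yield
$$
|M(r_z)|\le Cy^{-1}(K/y)^{1/2}K^{1/2}=CK\,y^{-3/2}.
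$$

\emph{Step 4.} For $t\ge0$, Cauchy's formula gives
$$
\varphi(t)=\frac1{2\pi i}\oint_{|z|=1}\big((1-z)^\gamma-(1-z)\big)\,r_z(t)\,dz .
$$
The first factor of the integrand is at most $C(1-\gamma)\,y^{3/4}(1+|\log y|)$ in modulus. Therefore
$$
|M(\varphi)|\le C(1-\gamma)K\oint y^{-3/4}(1+|\log y|)\,|dz|\le C(1-\gamma)K ,
$$
which completes the proof of \eqref{cont}.
\end{proof}

\subsection{Non-constant fields}
The next lemma uses averaging over translates of a cut-off, as in \cite{Li}.

\begin{lemma}\label{lem:field}
If $|\mathrm{curl}(A_2-A_1)|\le b$ on $\R^d$ and $0<\eps\le1$, then
$$
S_N(\Omega;A_2)\le(1+\eps)\,S_N(\Omega;A_1)+Cb\,\eps^{-1/2}N .
$$
\end{lemma}

\begin{proof}
We may assume $b>0$. The Poincar\'e gauge centred at $y$ gives $A_2-A_1=a_y+\nabla\phi_y$ with $|a_y(x)|\le Cb|x-y|$. Fix a real $\chi\in C_0^\infty(\R^d)$ with $\int\chi^2=1$, and put $\chi_y(x)=\ell^{-d/2}\chi((x-y)/\ell)$. Let $u_j$ be the eigenfunctions of $H_\Omega(A_1)$, and let $f_{j,y}=e^{i\phi_y}\chi_yu_j$. The operator $\sum_{j\le N}\int|f_{j,y}\rangle\langle f_{j,y}|\,dy$ has trace $N$, and by Bessel's inequality it lies between $0$ and $1$. Hence
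\begin{align*}
S_N(\Omega;A_2)&\le\sum_{j\le N}\int\|(i\nabla+A_1+a_y)\chi_yu_j\|^2dy\\
&\le(1+\eps)\big(S_N(\Omega;A_1)+CN\ell^{-2}\big)+C\eps^{-1}b^2\ell^2N .
\end{align*}
Choose $\ell^2=\sqrt\eps/b$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:var}]
Scale to $|\Omega|=1$. Lemma \ref{lem:field}, together with \eqref{lyd} for zero field, gives
$$
S_N(\Omega;A)\ge(1-\eps)\big(C_dN^{1+\frac2d}+cN^{1+\frac1d}\big)-Cb\,\eps^{-1/2}N .
$$
Take $\eps$ to be a small multiple of $N^{-1/d}$. The last term is then $O(bN^{1+1/(2d)})$, and it can be absorbed if $N\ge Cb^{2d}$.
\end{proof}

\section{\bf Further improvements}

We finally turn to the best constant in the remainder. Whether the sets which maximise a Riesz mean converge to a ball is listed as an open question in \cite{FL2}. The answer is known to be positive among convex sets and among their disjoint unions; see \cite{La,FL1,FL2}. The next theorem answers the question among all open sets, for Dirichlet conditions and $\gamma\ge1$.

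\begin{theorem}\label{thm:ball}
Let $\gamma\ge1$. There is a constant $0<\kappa_{\gamma,d}\le\frac14L^{cl}_{\gamma,d-1}$, equal to $\frac14L^{cl}_{\gamma,d-1}$ if $\gamma\ge\frac32$, such that for every fixed $A$ with bounded curl,
\begin{align}
\inf_{|\Omega|=1}\D_\gamma(\Omega,A,\Lambda)&=\big(\kappa_{\gamma,d}I_d+o(1)\big)\Lambda^{\gamma+\frac{d-1}2},&&\Lambda\to\infty,\label{opt1}\\
\inf_{|\Omega|=1}S_N(\Omega;A)&=C_dN^{1+\frac2d}+\big(\kappa_{1,d}I_d+o(1)\big)\big(N/L^{cl}_{0,d}\big)^{1+\frac1d},&&N\to\infty.\label{opt2}
\end{align}
Suppose that sets $\Omega_n$ of unit volume attain either infimum, up to the stated error, along a sequence $\Lambda_n\to\infty$ or $N_n\to\infty$. Then $|\Omega_n\triangle\mathcal B_n|\to0$ for suitable balls $\mathcal B_n$ of unit volume.
\end{theorem}

\begin{remark}
We expect that $\kappa_{\gamma,d}$ equals the Weyl coefficient $\frac14L^{cl}_{\gamma,d-1}$ also for $1\le\gamma<\frac32$. We have not been able to prove this. In the plane, \eqref{headline} and Theorem \ref{thm:ball} place the coefficient of $N^{3/2}$ in \eqref{opt2} between $\pi/5$ and the value $8\pi/3$ given by the disc.
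\end{remark}

The proof follows the usual scheme for surface energies, with a cell problem, a blow-up argument as in \cite{FM}, and concentration-compactness. Theorem \ref{thm:dir} supplies the compactness. We take the standard facts about sets of finite perimeter from \cite{AFP}.

Until the last step of the proof we let $A=0$ and $\Lambda=1$. Put $F(t)=(1-t)_+^\gamma$, $p=L^{cl}_{\gamma,d}$ and $\D(\omega)=\D_\gamma(\omega,0,1)$. For an open set $\omega$ of finite measure with eigenpairs $(\lambda_j,u_j)$, let
$$
t_\omega=\sum_jF(\lambda_j)|u_j|^2,\qquad e_\omega=p\one_\omega-t_\omega,\qquad\text{so that}\qquad\D(\omega)=\int e_\omega .
$$

\begin{lemma}\label{lem:loc}
{\rm(a)} For real, bounded, Lipschitz $\chi$ we have $\int\chi^2e_\omega\ge-C\int|\nabla\chi|^2$.

{\rm(b)} Let $\chi_0,\dots,\chi_m$ be real, compactly supported Lipschitz functions with $\sum\chi_i^2\le1$. If $\Omega$ contains $\{\chi_0\ne0\}$ and the sets $\omega_i\cap\{\chi_i\ne0\}$, $i\ge1$, then
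$$
\tr F(-\Delta_\Omega)\ge p\int\chi_0^2+\sum_{i\ge1}\int\chi_i^2\,t_{\omega_i}-C\sum_{i\ge0}\int|\nabla\chi_i|^2 .
$$
\end{lemma}

\begin{proof}
Let $u$ be a Dirichlet eigenfunction of energy $\lambda<1$, or a plane wave of that energy if $\chi$ has compact support. Then $f=\chi u$ satisfies $\|\nabla f\|^2-\lambda\|f\|^2=\int|\nabla\chi|^2|u|^2$. Since $F$ lies above its tangent at $\lambda$,
\begin{equation}\label{tangent}
\langle f,F(-\Delta)f\rangle\ge F(\lambda)\int\chi^2|u|^2-\gamma\int|\nabla\chi|^2|u|^2 .
\end{equation}
The same holds with $-\Delta_\Omega$ in place of $-\Delta$ if $f\in H_0^1(\Omega)$. Part (a) follows from $p\int_\omega\chi^2=\sum_j\langle\chi u_j,F(-\Delta)\chi u_j\rangle$, \eqref{tangent} and \eqref{heat}. For (b) consider
$$
W=\chi_0\one(-\Delta<1)\chi_0+\sum_{i\ge1}\chi_i\one(-\Delta_{\omega_i}<1)\chi_i\le1 .
$$
Then $\tr F(-\Delta_\Omega)\ge\tr WF(-\Delta_\Omega)$. Expand $W$ in plane waves and eigenfunctions. All the resulting functions $f$ lie in $H_0^1(\Omega)$, so \eqref{tangent} and \eqref{heat} give the claim.
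\end{proof}

A \emph{cell} is a triple $(\omega,r,w)$ with $\omega$ open of finite measure, $w\ge1$ and $r\ge4w$. Put $Q_r=(-\frac r2,\frac r2)^d$, $\HH=\{x_d<0\}$ and $Z_{r,w}=Q_r\setminus\overline{Q_{r-2w}}$. The cut-offs of the cell are
$$
\chi=\sin\phi,\qquad\eta=\cos\phi,\qquad\phi(x)=\tfrac\pi2\min\big(1,\dist(x,Q_r^c)/w\big).
$$
They satisfy $\int(|\nabla\chi|^2+|\nabla\eta|^2)\le Cr^{d-1}/w$. The \emph{cost} of the cell is
$$
J=\frac1{r^{d-1}}\int\chi^2e_\omega+C_*\Big(\frac{|(\omega\triangle\HH)\cap Z_{r,w}|}{r^{d-1}}+\frac1w+\frac wr\Big),
$$
where $C_*=C_*(d,\gamma)$ is fixed in the next proof. Let $\kappa=\kappa_{\gamma,d}$ be the infimum of all costs. It is finite by Lemma \ref{lem:loc}(a).

\begin{lemma}\label{lem:up}
Let $\PP\ni0$ be a bounded open convex polytope, and let $J$ be the cost of a cell. For large $L$ there are open sets $\Omega^L$ with $(L-L_0)\PP\subset\Omega^L\subset(L+L_0)\PP$, where $L_0$ does not depend on $L$, such that
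$$
\limsup_{L\to\infty}L^{1-d}\,\D(\Omega^L)\le J\Per(\PP).
$$
\end{lemma}

\begin{proof}
Put a grid of mesh $r$ on each face of $L\PP$, and discard the parts within a suitable fixed distance of the other faces. This yields rigid motions $g_1,\dots,g_m$ such that the cubes $g_iQ_r$ are disjoint,
$$
L\PP\cap g_iQ_r=g_i(\HH\cap Q_r),\qquad mr^{d-1}=(1+o(1))\Per(L\PP).
$$
Let $\omega_i,\chi_i,\eta_i$ be the images of $\omega,\chi,\eta$ under $g_i$. Put
$$
X=\bigcup_ig_i\overline{Q_{r-2w}},\qquad v=\min\big(1,\dist(\cdot,(L\PP)^c)\big),\qquad\chi_0=v\prod_i\eta_i,
$$
and define $\Omega^L=(L\PP\setminus X)\cup\bigcup_i(\omega_i\cap g_iQ_r)$. This set differs from $L\PP$ only within a fixed distance of the boundary, which gives the inclusions. By Lemma \ref{lem:loc}(b),
$$
\D(\Omega^L)\le m\int\chi^2e_\omega+p\int\Big(\one_{\Omega^L}-\chi_0^2-\sum_{i\ge1}\chi_i^2\one_{\omega_i}\Big)+C\sum_{i\ge0}\int|\nabla\chi_i|^2 .
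$$
Let $S=\{0<v<1\}\setminus X$. The integrand in the middle term is at most $1$. It vanishes outside the union of $S$ and the sets $g_i((\omega\triangle\HH)\cap Z_{r,w})$. Also $|\nabla\chi_0|^2\le2\cdot\one_S+2\sum_i|\nabla\eta_i|^2$. By convexity $|\{0<v<1\}|\le\Per(L\PP)$, so
$$
|S|\le\Per(L\PP)-m(r-2w)^{d-1}\le Cmwr^{d-2}+o(L^{d-1}).
$$
Hence $\D(\Omega^L)\le mr^{d-1}J+o(L^{d-1})$, provided that $C_*$ is large enough.
\end{proof}

By Theorem \ref{thm:dir} and \eqref{Kvol}, $\D(\Omega)\ge c|\Omega|^{1-1/d}$ whenever $|\Omega|\ge1$. Lemma \ref{lem:up} therefore shows that $\kappa>0$.

\begin{lemma}\label{lem:low}
Let $|\Omega_n|=L_n^d\to\infty$ and $\D(\Omega_n)=O(L_n^{d-1})$. Along a subsequence there are at most countably many sets $E_l$ of finite perimeter, and points $z_{n,l}$, such that $L_n^{-1}\Omega_n-z_{n,l}\to E_l$ in $L^1_{\rm loc}$ and
$$
\sum_l|E_l|=1,\qquad\liminf_{n\to\infty}L_n^{1-d}\,\D(\Omega_n)\ge\kappa\sum_l\Per(E_l).
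$$
\end{lemma}

\begin{proof}
\emph{Compactness.} By Theorem \ref{thm:dir}, $K_{\Omega_n}(1)=O(L_n^{d-1})$. Rescale the functions $\psi$ in \eqref{mm} by $L_n$. The coarea formula provides superlevel sets $G_n$, at levels in $(\frac14,\frac34)$, with $\Per(G_n)=O(1)$ and $|G_n\triangle L_n^{-1}\Omega_n|\to0$.

List the unit lattice cubes which meet $G_n$ in positive measure in order of decreasing mass, adding empty ones if the list is finite. Let $z_{n,k}$ be their centres and $a_{n,k}$ their masses. For large $n$ we have $a_{n,k}\le2/k$. For $k\ge4$, the relative isoperimetric inequality bounds $a_{n,k}^{1-1/d}$ by $C$ times the perimeter of $G_n$ in the cube. Hence
$$
\sum_{k>k_0}a_{n,k}=O(k_0^{-1/d})\qquad\text{uniformly in }n.
$$
Pass to a subsequence along which each $G_n-z_{n,k}$ converges in $L^1_{\rm loc}$, and each difference $z_{n,k}-z_{n,k'}$ is eventually constant or tends to infinity. Keep one index $l$ from each class of centres at bounded mutual distance, and call the corresponding limit $E_l$. The tail bound gives $\sum|E_l|\ge1$. The divergence of the centres gives $\sum|E_l|\le1$.

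\emph{Lower bound.} It suffices to consider finitely many $l$. Fix $\eps,\theta\in(0,\frac12)$ and $w\ge1$. For each $l$ there are finitely many disjoint cubes $g_iQ_{\ell_i}$, with rigid motions $g_i$, such that
$$
\sum_i\ell_i^{d-1}\ge\Per(E_l)-\eps,\qquad|(E_l\triangle g_i\HH)\cap g_iQ_{\ell_i}|\le\eps\,\ell_i^d .
$$
Indeed, by De Giorgi's structure theorem and the Vitali--Besicovitch covering theorem, almost all of the reduced boundary is covered by disjoint balls in which $E_l$ is as close to a half-space as we wish. One then fills most of their equatorial discs with cubes.

Translate these cubes by $z_{n,l}$ and dilate them by $L_n$. For large $n$ all of them are disjoint. In each cube, $\Omega_n$ differs from the half-space by a set of measure at most $2\eps(\ell_iL_n)^d$. The cube contains at least $\theta\ell_iL_n/2w$ disjoint concentric frames $Z_{r,w}$ with $(1-\theta)\ell_iL_n\le r\le\ell_iL_n$. In one of them, say with $r=r_i$, the difference has measure at most $C\eps w\,r_i^{d-1}/\theta$. Let $\chi_i,\eta_i$ be the corresponding cut-offs. The definition of $\kappa$ gives
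$$
\int\chi_i^2e_{\Omega_n}\ge r_i^{d-1}\Big(\kappa-C\Big(\frac{\eps w}\theta+\frac1w+\frac w{r_i}\Big)\Big).
$$
Since $1-\sum\chi_i^2=\prod\eta_i^2$, Lemma \ref{lem:loc}(a) gives
$$
\D(\Omega_n)\ge\sum_i\int\chi_i^2e_{\Omega_n}-\frac Cw\sum_ir_i^{d-1}.
$$
Now let $n\to\infty$, then $\eps\to0$, and finally $\theta\to0$ and $w\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
\emph{Riesz means.} Fix $\eps\in(0,1)$, a cell with $J\le\kappa+\eps$, and a polytope with $|\PP|=1$ and $\Per(\PP)\le I_d+\eps$. Given a large $V$, let $L=V^{1/d}-L_0$. Add to $\Omega^L$ a disjoint ball of volume $V-|\Omega^L|=O(L^{d-1})$. By Theorem \ref{thm:dir} and \eqref{Khardy}, the deficit of this ball is $o(L^{d-1})$. Letting $\eps\to0$, we obtain
$$
\limsup_{V\to\infty}V^{\frac1d-1}\inf_{|\Omega|=V}\D(\Omega)\le\kappa I_d .
$$
Conversely, in Lemma \ref{lem:low} the isoperimetric inequality gives
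$$
\sum_l\Per(E_l)\ge I_d\sum_l|E_l|^{1-\frac1d}\ge I_d .
$$
Equality forces one $E_l$ to be a ball of unit volume and the others to be null sets. In that case the convergence holds in $L^1$, because the volumes agree. The argument applies to every subsequence of an almost optimal sequence. After scaling, this proves \eqref{opt1} and the convergence to a ball.

\emph{Sums.} Let $\gamma=1$. By \eqref{legendre} and \eqref{opt1}, we only need the upper bound in \eqref{opt2}. Indeed, almost minimisers of $S_N$ are then almost minimisers of $\D_1(\cdot,0,\Lambda_N)$.

Put $V_N=N/L^{cl}_{0,d}$ and $L^d=(1-\eps)V_N$. By domain monotonicity and Weyl's law for $\PP$, the set $\Omega^L$ has $n=(1-\eps+o(1))N$ eigenvalues below $1$. Their sum is $n-p|\Omega^L|+\D(\Omega^L)$. Let $k=N-n$, and let $U$ be a cube of volume $k/L^{cl}_{0,d}$ which is disjoint from $\Omega^L$. Counting lattice points gives
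$$
\sqrt{\lambda_j(U)}\le|U|^{-1/d}\big((j/L^{cl}_{0,d})^{1/d}+\pi\sqrt d\big).
$$
Since $p=\frac2{d+2}L^{cl}_{0,d}$, it follows that $S_k(U)\le k-p|U|+Ck^{1-1/d}$. The union $\Omega^L\cup U$ has volume $V=(1+o(1))V_N$, and
$$
S_N(\Omega^L\cup U)\le N-pV+\big(J\Per(\PP)+C\eps^{1-\frac1d}+o(1)\big)V_N^{1-\frac1d}.
$$
Rescaling to unit volume multiplies this by $V^{2/d}$. For every $V>0$ we have $(N-pV)V^{2/d}\le C_dN^{1+2/d}$. Letting $\eps\to0$ gives \eqref{opt2}.

\emph{The constant.} A ball of unit volume has deficit $(\frac14L^{cl}_{\gamma,d-1}I_d+o(1))\Lambda^{\gamma+(d-1)/2}$, see \cite{FG}. Hence $\kappa\le\frac14L^{cl}_{\gamma,d-1}$. For $\gamma\ge\frac32$ we use the following consequence of \cite{LW}, see \cite{W,GLW}. With $\alpha=\gamma+\frac{d-1}2$,
$$
\tr(-\Delta_\Omega-1)_-^\gamma\le L^{cl}_{\gamma,d-1}\int_{\R^{d-1}}\sum_I\sum_{k\ge1}\Big(1-\frac{\pi^2k^2}{|I|^2}\Big)_+^\alpha dx',
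$$
where $I$ runs over the components of $\{x_d:(x',x_d)\in\Omega\}$. The sum over $k$ is at most $L^{cl}_{\alpha,1}|I|$, and the difference tends to $\frac12$ as $|I|\to\infty$. Also $L^{cl}_{\gamma,d-1}L^{cl}_{\alpha,1}=L^{cl}_{\gamma,d}$. Apply this to $\Omega^L$ with $\PP=(-\frac12,\frac12)^{d-1}\times(-\tau,\tau)$. As $\Omega^L\supset(L-L_0)\PP$, we get
$$
\D(\Omega^L)\ge\big(\tfrac12L^{cl}_{\gamma,d-1}-o(1)\big)L^{d-1}.
$$
Since $\Per(\PP)\to2$ as $\tau\to0$, Lemma \ref{lem:up} shows that every cost is at least $\frac14L^{cl}_{\gamma,d-1}$.

\emph{Magnetic fields.} Let $|\Omega|=1$, and let $\{A_1,A_2\}=\{0,A\}$ in either order. Recall that $\tr(H_\Omega-\Lambda)_-=\max_{N\ge0}(N\Lambda-S_N)$. For large $\Lambda$, Lemma \ref{lem:field} with $\eps=\Lambda^{-2/3}$ gives
$$
\tr(H_\Omega(A_2)-\Lambda)_-\ge\tr(H_\Omega(A_1)-\Lambda')_-,\qquad\Lambda'=\Lambda-O(\Lambda^{1/3}).
$$
By \eqref{heat} and \eqref{al}, the field therefore changes $\D_\gamma$ by $O(\Lambda^{\gamma+d/2-2/3})$, uniformly in $\Omega$. Similarly, take $\eps=N^{-4/(3d)}$. If one of the two sums $S_N(\Omega;A)$ and $S_N(\Omega;0)$ is $O(N^{1+2/d})$, then they differ by $O(N^{1+2/(3d)})$. Both errors are absorbed by the error terms in \eqref{opt1} and \eqref{opt2}. All claims thus carry over from zero field to $A$.
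\end{proof}

\end{document}
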